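\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Ped}{Ped}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Stably Finite Groupoid Algebras]{AF-Embeddability of Stably Finite Amenable Groupoid Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an amenable \'etale groupoid acting on a type I $C^*$-algebra $C$. We prove that $C \rtimes G$ embeds into an AF-algebra whenever it is stably finite. No assumption is made on the unit space, the isotropy, the ideals, or the traces. It follows that the Blackadar--Kirchberg conjecture holds for every separable nuclear $C^*$-algebra with a Cartan subalgebra: for these algebras, stable finiteness, quasidiagonality, and AF-embeddability coincide.
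\end{abstract}

\maketitle

\section{Introduction}\label{sec:Introduction}

An \'etale groupoid is a topological groupoid whose range and source maps are local homeomorphisms. The $C^*$-algebras of such groupoids include the crossed products of spaces by discrete groups and the algebras of topological graphs. If a twist is allowed, they include every $C^*$-algebra with a Cartan subalgebra \cite{Renault}, and therefore every classifiable simple $C^*$-algebra \cite{Li}.

Our subject is the question of when these algebras embed into AF-algebras. A subalgebra of an AF-algebra is quasidiagonal, and a quasidiagonal $C^*$-algebra is stably finite (see \cite[Chapters 7 and 8]{BrownOzawa}). The Blackadar--Kirchberg conjecture \cite{BlackadarKirchberg} predicts that both implications can be reversed for nuclear $C^*$-algebras.

Pimsner's work \cite{Pimsner} gives the conjecture for the crossed product of a compact metric space by one homeomorphism, and Schafhauser extended it to compact topological graphs without sinks \cite{SchafhauserTG}. There are related results for cofinal $2$-graphs \cite{CHS}, for local homeomorphisms of totally disconnected spaces \cite{Lima}, and, as regards quasidiagonality, for minimal ample groupoids \cite{RainoneSims}. Spielberg embedded the type I algebras all of whose quotients are stably finite \cite{Spielberg}. The two most general theorems concern opposite extremes. Gabe solved the embedding problem for exact algebras with no traces \cite{GabeAF}, and Schafhauser, following \cite{TWW}, treated algebras with a faithful trace.

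\begin{theorem}[Theorem A in \cite{SchafhauserAF}]\label{thm:Schafhauser}
A separable exact $C^*$-algebra which satisfies the UCT and has a faithful amenable tracial state has a trace-preserving embedding into a simple unital AF-algebra with a unique tracial state.
\end{theorem}

A typical non-simple algebra lies between these extremes. The recent survey \cite{SchafhauserSurvey} records that the embedding problem is open for $C(X) \rtimes \Z^2$, even for the Cantor set $X$, and that stably finite type I algebras are not known to be quasidiagonal. We prove the conjecture for all crossed products of type I algebras by amenable \'etale groupoids (Theorem \ref{thm:Main}). In particular, \emph{every stably finite nuclear $C^*$-algebra with a Cartan subalgebra is AF-embeddable} (Corollary \ref{cor:Cartan}). This is the class for which Barlak and Li proved the UCT \cite{BarlakLi}. Our argument uses the UCT, and we do not settle the conjecture for arbitrary nuclear algebras.

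The proof has three parts. First, a stably finite exact algebra has a chain of ideals, possibly uncountable, in which each gap carries a faithful trace annihilating the index map. This adapts to the Cuntz semigroup the $K$-theoretic arguments of Spielberg \cite{Spielberg} and Brown and Dadarlat \cite{BrownDadarlat} for a single extension.

The second part is the point of the paper. When the groupoid has isotropy, the ideals in this chain need not come from the dynamics, and the quotients are not known to satisfy the UCT. Composing the traces with the conditional expectation repairs the ideals, but it changes the pairings with $K$-theory. We show that the new traces still annihilate the index maps (Theorem \ref{thm:Regular}). For a group one could tensor with the regular representation, as in the localization at the unit element of Antonini, Azzali, and Skandalis \cite{AAS}. A groupoid has no evident regular representation of finite trace, and we use two partial substitutes. One is flat but only measurable, and comes from the Connes--Feldman--Weiss theorem. The other is continuous but not flat, and comes from Pardon's vector bundles on orbispaces. On Tu's proper algebra their difference is nilpotent, and this is enough.

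The third part turns such a chain into an AF-embedding. It develops the homotopy arguments of Voiculescu \cite{Voiculescu} and Ozawa \cite{Ozawa}, with Theorem \ref{thm:Schafhauser} used to cross the gaps.

Sections \ref{sec:Groupoids} and \ref{sec:Absorbing} collect the known results we need about groupoids and absorbing representations. The three parts of the proof occupy Sections \ref{sec:Chains}, \ref{sec:Traces}, and \ref{sec:Embeddings}, and the main results are assembled in Section \ref{sec:Finiteness}.

Some conventions are in force everywhere. Spaces and groupoids are second countable, locally compact, and Hausdorff. Apart from multiplier algebras, their quotients, and von Neumann algebras, $C^*$-algebras are separable. We write $A^+$ for $A$ with a new unit adjoined, and $A$ is \emph{stably finite} if every isometry in every $M_n(A^+)$ is unitary. The compact operators on $H = \ell^2(\mathbb{N})$ are denoted by $\K$. A \emph{trace} on $A$ is a densely finite, lower semicontinuous tracial weight $\tau$. It is finite on the Pedersen ideal $\Ped(A)$, it induces a map $\tau_*: K_0(A) \to \R$, and its \emph{null ideal} is $\{a : \tau(a^*a) = 0\}$.

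\section{Groupoid Crossed Products}\label{sec:Groupoids}

Throughout, $G$ is an amenable \'etale groupoid with unit space $X$. A \emph{$G$-algebra} is a $C_0(X)$-algebra $C$ with a continuous action of $G$. For $O \subseteq X$ open, put $C_O = C_0(O)C$. An action amounts to a family of isomorphisms $C_{s(S)} \to C_{r(S)}$, $a \mapsto S \cdot a$, indexed by the open bisections $S \subseteq G$, which is multiplicative in $S$, is compatible with the action on $C_0(X)$, and in which open subsets of $X$ act identically. The crossed product $C \rtimes G$ is the closed span of elements $a u_S$ with $a \in C_{r(S)}$. Here the $u_S$ are partial isometries in the bidual which implement the action, and $C \rtimes G$ is universal for such covariant representations \cite{QuiggSieben}.

The functor $C \mapsto C \rtimes G$ is exact and continuous. By amenability it preserves nuclearity, and the conditional expectation
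\[ \E: C \rtimes G \to C, \qquad \E(a u_S) = 1_{S \cap X}\, a, \]
is faithful \cite{ADR}. Applying this to $C/J$ for an invariant ideal $J \subseteq C$ gives
\begin{equation}\label{eq:Ideal}
J \rtimes G = \{ x \in C \rtimes G : \E(x^*x) \in J \}.
\end{equation}
A trace $\tau$ on $C \rtimes G$ is \emph{regular} if $\tau = \tau \circ \E$. We write $\otimes_X$ for the maximal tensor product over $C_0(X)$. It is exact, and it induces functors on the Kasparov category $KK^G$.

\begin{theorem}[Tu \cite{Tu}]\label{thm:Tu}
There are a proper $G$-space $Z$, a $G \ltimes Z$-algebra $\mathcal{A}$, and an invertible element $D \in KK^G(\mathcal{A}, C_0(X))$.
\end{theorem}

The following consequence is proved in \cite[Section 4.1]{BonickeProietti}.

\begin{theorem}\label{thm:UCT}
If $C$ is a type I $G$-algebra, then $C \rtimes G$ satisfies the UCT.
\end{theorem}

\begin{definition}
A \emph{local finite group} $(\Gamma, O)$ in $G$ consists of a finite group $\Gamma$, an open set $O \subseteq X$, and disjoint open bisections $(S_g)_{g \in \Gamma}$, each with range and source $O$, such that $S_1 = O$ and $S_g S_h = S_{gh}$.
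\end{definition}

\begin{theorem}[Pardon]\label{thm:Pardon}
Let $W$ be a proper $G$-space with $W/G$ compact. There are an equivariant Hermitian vector bundle $V$ over $W$ of constant rank $d \geq 1$ and open sets $Y_1, \ldots, Y_n$ with $W = \bigcup_j G Y_j$ such that each $Y = Y_j$ has the following property. For some local finite group $(\Gamma, O)$, the set $Y$ lies over $O$ and is $\Gamma$-invariant,
\[ (G \ltimes W)|_Y = \Gamma \ltimes Y, \qquad \text{and} \qquad V|_Y \cong Y \times \CC[\Gamma]^{d/|\Gamma|} \quad \text{equivariantly}. \]
\end{theorem}

\begin{proof}
By the slice theorem for proper actions (see \cite{BonickeProietti}), every point of $W$ has a neighborhood $Y$ with $(G \ltimes W)|_Y = \Gamma \ltimes Y$, where $\Gamma$ is the stabilizer of the point. So $G \ltimes W$ presents a compact orbispace. Theorem 1.1 of \cite{Pardon} gives a vector bundle of constant positive rank on it whose fibers are multiples of the regular representations of the stabilizers. Shrink each $Y$ until the bundle is equivariantly trivial over it, and pass to a finite subcover of $W/G$.
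\end{proof}

\section{Absorbing Representations}\label{sec:Absorbing}

Let $B = \K \otimes D$ for a $C^*$-algebra $D$. A $*$-homomorphism $\pi: A \to M(B)$ is \emph{absorbing} if for every $*$-homomorphism $\sigma: A \to M(B)$ there are unitaries $u_n$ such that $u_n(\pi(a) \oplus \sigma(a))u_n^* - \pi(a)$ lies in $B$ and tends to $0$ for each $a \in A$. Any two absorbing representations are therefore unitarily equivalent modulo $B$, with arbitrarily small error on a given finite set. Two $*$-homomorphisms $\varphi, \psi: A \to M(B)$ which agree modulo $B$ define a class $[\varphi, \psi] \in KK(A, D)$.

\begin{theorem}\label{thm:Absorbing}
Let $A$ be nuclear.
\begin{enumerate}
\item If $\rho$ is a faithful unital representation of $A^+$ on $H$ whose range meets $\K$ trivially, then $\rho|_A \otimes 1$ is absorbing \cite{Kasparov}.
\item If $D$ is a simple unital AF-algebra and a unital $*$-homomorphism $\pi: A^+ \to M(B)$ sends all non-zero elements to full elements, then $\pi|_A$ is absorbing \cite{ElliottKucerovsky, KucerovskyNg, GabeAbs}.
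\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:KK}
Let $A$ be nuclear and let $\pi: A \to M(B)$ be absorbing, with image $\dot\pi$ in $M(B)/B$.
\begin{enumerate}
\item If $\beta: A \to M(B)/B$ has trivial class in $\operatorname{Ext}(A, D)$, then a multiplier unitary conjugates $\beta \oplus \dot\pi$ to $\dot\pi$.
\item Every element of $KK(A, D)$ has the form $[\psi, \pi]$ \cite{Thomsen, Dadarlat}.
\item If $[\varphi, \psi] = 0$, there are unitaries $w_n \in M_2(B)^+$ with $w_n(\varphi \oplus \pi)(a)w_n^* \to (\psi \oplus \pi)(a)$ for all $a \in A$ \cite{DadarlatEilers}.
\end{enumerate}
\end{theorem}

We will take $D$ to be an AF-algebra with $K_0(D)$ a rational vector space. If $A$ is nuclear and satisfies the UCT, then
\begin{equation}\label{eq:UCT}
\begin{aligned}
KK(A, D) &= \operatorname{Hom}(K_0(A), K_0(D)), \\
\operatorname{Ext}(A, D) &= \operatorname{Hom}(K_1(A), K_0(D)),
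\end{aligned}
\end{equation}
where an extension corresponds to its index map.

\section{Chains of Ideals}\label{sec:Chains}

\begin{definition}
A \emph{chain} in $A$ is a totally ordered set of ideals which contains $0$ and $A$ and is closed under intersections and closures of unions. A \emph{jump} is a pair $I \subsetneq J$ of members with no member strictly between them. The chain is \emph{balanced} if for each jump $I \subsetneq J$ there is a trace $\tau$ on $J$ with null ideal $I$ such that $\tau_*$ vanishes on the kernel of $K_0(J) \to K_0(A)$.
\end{definition}

We use the Cuntz semigroup $\Cu(A)$ and its relation $\ll$, for which see \cite{ERS}. Every element is the supremum of a $\ll$-increasing sequence, and addition respects both suprema and $\ll$. Ideals of $A$ correspond to hereditary submonoids closed under suprema. When $A$ is exact, each monoid map $\nu: \Cu(A) \to [0, \infty]$ preserving order and suprema defines a lower semicontinuous tracial weight by
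\begin{equation}\label{eq:Functional}
\tau(a) = \int_0^\infty \nu[(a - t)_+] \, dt
\end{equation}
(see \cite[Section 4]{ERS} and \cite[Remark 2.29]{BlanchardKirchberg}; this rests on Haagerup's theorem on quasitraces).

\begin{theorem}\label{thm:Chain}
Every unital, exact, stably finite $C^*$-algebra $A$ has a balanced chain.
\end{theorem}

\begin{proof}
We begin by noting that $y + z \ll y$ in $\Cu(A)$ forces $z = 0$. Indeed $y \ll y$, so $y$ is the class of a projection \cite{BrownCiuperca}, and this projection would be infinite if $z \neq 0$.

Form the rational vector space with basis $\langle x \rangle$, $0 \neq x \in \Cu(A)$, and put $\langle 0 \rangle = 0$. Let $P$ be the cone generated by the vectors $\sum_j \langle y_j \rangle - \sum_i \langle x_i \rangle$ with $\sum_i x_i \ll \sum_j y_j$. It contains every $\langle z \rangle$. If $-\langle z \rangle \in P$, then clearing denominators and adding the relations gives $y + mz \ll y$ for some $y$ and some $m \geq 1$, so $z = 0$. Divide by $P \cap -P$ and extend the resulting partial order to a total order. We obtain a totally ordered rational vector space $R$ and a map $d: \Cu(A) \to R$ with $d(0) = 0$, $d(x) > 0$ for $x \neq 0$, and
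\begin{equation}\label{eq:Rank}
\sum_i x_i \ll \sum_j y_j \quad \Longrightarrow \quad \sum_i d(x_i) \leq \sum_j d(y_j).
\end{equation}

The order-convex subspaces $N \subseteq R$ are totally ordered by inclusion. For each of them, consider
\[ \{ x \in \Cu(A) : d(x') \in N \text{ whenever } x' \ll x \}. \]
This set is hereditary and closed under suprema. It is closed under addition by \eqref{eq:Rank}, since $z \ll x + y$ implies $z \ll x' + y'$ for some $x' \ll x$ and $y' \ll y$. Let $A_N$ be the corresponding ideal. Then $A_0 = 0$, $A_R = A$, and $N \mapsto A_N$ preserves intersections. It takes unions to closures of unions, because any $x$ with $d(x) \in N$ belongs to the displayed set. Hence the $A_N$ form a chain.

Let $I \subsetneq J$ be a jump. Take the largest $N$ with $A_N = I$ and the smallest $N'$ with $A_{N'} = J$. No convex subspace lies strictly between them, so $N'/N$ is archimedean, and there is an order-preserving linear map $f: N' \to \R$ with kernel $N$. Set $f = \infty$ on $R_+ \setminus N'$ and define
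\[ \nu(x) = \sup \{ f(d(x')) : x' \ll x \}. \]
Then $\nu$ preserves order and suprema, and $\nu(x) \leq f(d(x))$. It is subadditive by the argument above. It is superadditive because $x' \ll x$ and $y' \ll y$ give $x' + y' \ll z \ll x + y$ for some $z$. The weight $\tau$ in \eqref{eq:Functional} has null ideal $I$. It is densely finite on $J$, since $\nu[(a-t)_+] < \infty$ for $a \in J_+$ and $t > 0$.

An element of the kernel of $K_0(J) \to K_0(A)$ is the index of a unitary in some $M_n(A/J)$. Lift the unitary to a contraction $w_0$, and put $w = w_0\, g(w_0^*w_0)$ with $g(t) = \min(2, t^{-1/2})$. Then $a = 1 - w^*w$ and $b = 1 - ww^*$ lie in $\Ped(M_n(J))$, and $\tau_*$ takes the value $\tau(a) - \tau(b)$ on the index. For $0 < t'' < t' < t < 1$,
\[ [(b - t)_+] + [(t - b)_+] \leq [1_n] \ll [1_n] \leq [(a - t')_+] + [(t - a)_+]. \]
The elements $(t-a)_+ = (w^*w - (1-t))_+$ and $(t-b)_+ = (ww^* - (1-t))_+$ have the same class. Applying \eqref{eq:Rank} and cancelling in $R$ gives $d[(b-t)_+] \leq d[(a-t')_+]$. Hence $\nu[(b-t)_+] \leq \nu[(a-t'')_+]$, and integration yields $\tau(b) \leq \tau(a)$. By symmetry, $\tau(a) = \tau(b)$.
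\end{proof}

\section{Regular Traces}\label{sec:Traces}

In this section we compare the effects of $\tau$ and $\tau \circ \E$ on $K$-theory. The first step realizes both as restrictions of one trace on a larger crossed product. Tensor powers are taken over $C_0(X)$.

\begin{lemma}\label{lem:Auxiliary}
Let $J$ be a $G$-algebra, let $\tau$ be a non-zero trace on $J \rtimes G$, and fix finitely many local finite groups in $G$. There are a $G$-algebra $N$, invariant projections $p_0, p_1 \in M(N)$ with $C_0(X)p_i \subseteq N$, and traces $\tau_n$ on $(J \otimes_X N^{\otimes n}) \rtimes G$ for $n \geq 1$, with the following properties.
\begin{enumerate}
\item The projections $p_0$ and $p_1$ are equivalent in $M(N)$.
\item For each of the given $(\Gamma, O)$ there is a projection $e \in M(N_O)$ with $\sum_{g \in \Gamma} S_g \cdot e = p_1$.
\item The pullback of $\tau_n$ to $J \rtimes G$ under $a \mapsto a \otimes p_{i_1} \otimes \cdots \otimes p_{i_n}$ is $\tau$ if every $i_j$ is $0$, and is $\tau \circ \E$ otherwise.
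\end{enumerate}
In particular, $\tau \circ \E$ is a trace.
\end{lemma}

\begin{proof}
Let $\mathcal{M} \subseteq \B(\mathcal{H})$ be the von Neumann algebra generated by the GNS representation of $\tau$, and extend $\tau$ to a normal trace on $\mathcal{M}$. The action of $C_0(X)$ on $\mathcal{H}$ extends to a faithful normal representation $L^\infty(X, \mu) \to \mathcal{M}$ for some probability measure $\mu$. Its range commutes with $J$. The $u_S$ implement the action of $G$ on it, so $\mu$ is quasi-invariant. For $a \in \Ped(J_{r(S)})$ and $f \in L^\infty(X, \mu)$,
\begin{equation}\label{eq:Fixed}
\tau(f a u_S) = 0 \quad \text{if $f$ vanishes at the points fixed by $S$.}
\end{equation}
To see this, partition the other points of $r(S)$ into countably many Borel sets $Y$ with $S \cdot Y \cap Y = \emptyset$, and note that $\tau(1_Y f a u_S) = \tau(1_Y f a u_S 1_Y) = 0$.

\emph{The algebra $N$.} The orbit relation of $G$ is $\mu$-amenable \cite{ADR}. After discarding an invariant null set it is therefore hyperfinite \cite{CFW}, and so it is generated by an acyclic Borel graph. Lifting the edges of this graph to $G$ in a Borel way gives a homomorphic section from the relation into $G$. Write $\bar\gamma$ for its value at $(r(\gamma), s(\gamma))$. Then $\gamma \mapsto \bar\gamma$ is a Borel homomorphism which sends isotropy to units.

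Put $G^x = r^{-1}(x)$, let $G^x_x$ be the isotropy group, and define
\[ \mathcal{L}_x = L^\infty(\mathbb{T}^{G^x}) \rtimes G^x_x. \]
These are the von Neumann algebras of the Borel field of countable groups $\Z^{(G^x)} \rtimes G^x_x$. Let $v_h \in \mathcal{L}_x$ be the unitary corresponding to $h \in G_x^x$. Translation and conjugation by $\gamma \in G$ give a trace-preserving isomorphism $\beta_\gamma: \mathcal{L}_{s(\gamma)} \to \mathcal{L}_{r(\gamma)}$, and $\beta_h = \Ad v_h$ for $h \in G^x_x$. Let $\mathcal{N}_x = M_2(\mathcal{L}_x)$, with diagonal matrix units $p_0, p_1$ and canonical trace $\Tr$ normalized by $\Tr(p_i) = 1$. Define
\[ \alpha_\gamma = \mathrm{id}_{M_2} \otimes \beta_{\bar\gamma}, \qquad z_\gamma = p_0 + v_{\gamma \bar\gamma^{-1}}\, p_1, \qquad \omega_\gamma = \Ad z_\gamma \circ \alpha_\gamma. \]
Isotropy acts trivially under $\alpha$, and $z_{\gamma\gamma'} = z_\gamma \alpha_\gamma(z_{\gamma'})$. Thus $\omega$ is an action. It fixes $p_0$ and $p_1$ and equals $\beta$ on the corner cut down by $p_1$. Applying these fiberwise, we obtain $\alpha_S$, $z_S$, $\omega_S$ for each open bisection $S$, and a map $\Tr: \mathcal{N} \to L^\infty(X, \mu)$, where $\mathcal{N} = \int^\oplus \mathcal{N}_x \, d\mu(x)$.

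Given $(\Gamma, O)$ and $x \in O$, the set $G^x \cap \bigcup_g S_g$ has $|\Gamma|$ elements, one of which is $x$. Identify $\mathbb{T}$ with $[0,1)$, and let $e(x) \leq p_1$ be the indicator function of the event that, among these $|\Gamma|$ coordinates, the one at $x$ is the largest. Then $\sum_g \omega_{S_g}(e) = 1_O\, p_1$. Choose a separable $C^*$-subalgebra $N \subseteq C_0(X)\mathcal{N}$ which contains the images of $M_2(C_0(X))$ and of each $C_0(O)e$, and which satisfies $\omega_S(N_{s(S)}) \subseteq N$ for all $S$. This is possible because it is enough to treat a countable base of bisections. With the action $\omega$, the algebra $N$ satisfies (1) and (2).

\emph{The traces.} Let $\mathcal{N}_n = \int^\oplus \mathcal{N}_x^{\otimes n} \, d\mu(x)$, and keep the symbols $\alpha_S$, $z_S$, $\Tr$ for the $n$th tensor powers. Form a Hilbert space from $\mathcal{N}_n \odot \mathcal{H}$ using $\langle m \otimes \zeta, m' \otimes \zeta' \rangle = \langle \zeta, \Tr(m^*m')\zeta' \rangle$. Let $N^{\otimes n}$ act on the first factor, let $J$ act on the second, and let $S$ act by $m \otimes \zeta \mapsto z_S \alpha_S(m) \otimes u_S \zeta$. This is a covariant representation. Compressing it by the operator $\zeta \mapsto 1 \otimes \zeta$ gives a completely positive $J$-bimodule map
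\[ \Phi: (J \otimes_X N^{\otimes n}) \rtimes G \to \mathcal{M}, \qquad \Phi((a \otimes m)u_S) = \Tr(m z_S)\, a u_S. \]
Put $\tau_n = \tau \circ \Phi$. This is a lower semicontinuous weight, and it is densely finite since $\tau_n(b \cdot b)$ is bounded for $b \in \Ped(J)_+$.

To see that it is tracial, take $x = (a \otimes m)u_S$ and $y = (a' \otimes m')u_T$ with $a \in \Ped(J_{r(S)})$ and $a' \in \Ped(J_{r(T)})$. With $k = mz_S$ and $k' = m'z_T$, the cocycle identity and the trace property of $\tau$ give
\begin{align*}
\tau(\Phi(xy)) &= \tau\big( \Tr(k\, \alpha_S(k'))\, a u_S a' u_T \big), \\
\tau(\Phi(yx)) &= \tau\big( \Tr(\alpha_S(k')\, \alpha_{ST}(k))\, a u_S a' u_T \big).
\end{align*}
The two functions agree at the points fixed by $ST$, because $\alpha$ is trivial on isotropy. So the two values agree by \eqref{eq:Fixed}. By linearity and continuity,
\[ \tau\big(b\, \Phi(x^* c^2 x)\, b\big) = \tau\big(c\, \Phi(x b^2 x^*)\, c\big) \]
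for all $x$ in the crossed product and all $b, c \in \Ped(J)_+$. Letting $b^2$ and $c^2$ increase through an approximate unit of $J$ gives $\tau_n(x^*x) = \tau_n(xx^*)$.

Finally let $\tau'$ be the pullback in (3). Then $\tau'(au_S) = \tau(f a u_S)$, where $f = \prod_j \Tr(p_{i_j} z_S)$. If every $i_j$ is $0$, then $f = 1$ on $r(S)$. Otherwise, for $\gamma \in S$, the value $f(r(\gamma))$ is $1$ if $\gamma = \bar\gamma$ and $0$ if not. Then $f = 1_{S \cap X}$ at the points fixed by $S$, and $\tau'(au_S) = \tau(\E(au_S))$ by \eqref{eq:Fixed}. In both cases, cutting down by an approximate unit in $\Ped(J)$ extends the equality to all positive elements.
\end{proof}

\begin{theorem}\label{thm:Regular}
Let $J$ be an invariant ideal in a $G$-algebra $C$ and let $\tau$ be a trace on $J \rtimes G$. If $\tau_*$ vanishes on the kernel of $K_0(J \rtimes G) \to K_0(C \rtimes G)$, then so does $(\tau \circ \E)_*$.
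\end{theorem}

\begin{proof}
We may assume $\tau \neq 0$. For a $G$-algebra $B$, write $\mathsf{K}(B) = K_0(B \rtimes G) \otimes \Q$. This functor is half-exact and continuous, and it factors through $KK^G$. Let $x \in \mathsf{K}(J)$ vanish in $\mathsf{K}(C)$. By Theorem \ref{thm:Tu} and continuity, there is an invariant open set $U \subseteq Z$, whose closure $W$ has $W/G$ compact, such that for $P = \mathcal{A}_U$ we have
\[ x = D_* y, \quad \text{where } y \in \mathsf{K}(P \otimes_X J) \text{ vanishes in } \mathsf{K}(P \otimes_X C). \]
Here $D_*: \mathsf{K}(P \otimes_X B) \to \mathsf{K}(B)$ is the natural map induced by $P \subseteq \mathcal{A}$ and $D$. Choose $V, d, Y_1, \ldots, Y_n$ by Theorem \ref{thm:Pardon}, and apply Lemma \ref{lem:Auxiliary} to the local finite groups belonging to the $Y_j$.

Let $B$ be a $G \ltimes W$-algebra. Tensoring $B$ with the sections of $V$ gives an equivariant correspondence from $B$ to itself on which $B$ acts by compact operators. Let $\xi: \mathsf{K}(B) \to \mathsf{K}(B)$ be $1/d$ times the induced map. Let
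\[ \iota_0, \iota_1: \mathsf{K}(B) \to \mathsf{K}(B \otimes_X N) \]
be induced by $b \mapsto b \otimes p_0$ and $b \mapsto b \otimes p_1$. All three maps are natural in $B$. In particular, $\xi$ commutes with $\iota_0$ and $\iota_1$. We claim that
\begin{equation}\label{eq:Local}
\iota_1 = \iota_1 \xi = \iota_0 \xi \quad \text{on } \mathsf{K}(B) \quad \text{if } B = C_0(GY_j)B \text{ for some } j.
\end{equation}

Put $Y = Y_j$ and consider the $\Gamma$-equivariant Hilbert modules $M_i = p_i(C_0(Y) \otimes_X N)$. The module $\CC[\Gamma] \otimes M_i$ is induced from the trivial subgroup, so it depends only on the underlying module of $M_i$. By Lemma \ref{lem:Auxiliary}(1), $\CC[\Gamma] \otimes M_0 \cong \CC[\Gamma] \otimes M_1$. By Lemma \ref{lem:Auxiliary}(2), $M_1 = \bigoplus_g g(eM_1)$ is itself induced from the trivial subgroup, so $\CC[\Gamma] \otimes M_1 \cong M_1^{|\Gamma|}$. Therefore
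\[ V \otimes M_0 \cong V \otimes M_1 \cong M_1^d \]
equivariantly for $(G \ltimes W)|_Y$. These isomorphisms extend uniquely, by translation, to $G$-equivariant isomorphisms over $GY$. Tensoring them with $B$ over $C_0(GY)$ identifies the correspondences which induce $d\iota_0\xi$, $d\iota_1\xi$, and $d\iota_1$. This proves \eqref{eq:Local}.

Let $\Delta$ be either $\iota_1 - \iota_1\xi$ or $\iota_1 - \iota_0\xi$. For a general $B$, put $B_j = C_0(GY_1 \cup \cdots \cup GY_j)B$ and $B_0 = 0$. By \eqref{eq:Local}, $\Delta$ vanishes on $\mathsf{K}(B_j/B_{j-1})$. By half-exactness it carries the image of $\mathsf{K}(B_j)$ into the image of $\mathsf{K}((B \otimes_X N)_{j-1})$. Hence the $n$-fold composite
\[ \Delta^n: \mathsf{K}(P \otimes_X J) \to \mathsf{K}(P \otimes_X J \otimes_X N^{\otimes n}) \]
is zero.

Define $\varphi = \tau_* D_*$ and $\psi = (\tau \circ \E)_* D_*$ on $\mathsf{K}(P \otimes_X J)$. By Lemma \ref{lem:Auxiliary}(3), the functional $(\tau_n)_* D_* \iota_{i_n} \cdots \iota_{i_1}$ is $\varphi$ if every $i_j$ is $0$, and is $\psi$ otherwise. Expanding $(\tau_n)_* D_* \Delta^n = 0$ for the two choices of $\Delta$ gives
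\[ \psi \circ (1 - \xi)^n = 0 \qquad \text{and} \qquad \psi \circ \big((1 - \xi)^n - (-\xi)^n\big) + \varphi \circ (-\xi)^n = 0. \]
Thus $\psi \circ \xi^n = \varphi \circ \xi^n$. Choose $f, g \in \Q[t]$ with $t^n f(t) + (1-t)^n g(t) = 1$. Then
\[ (\tau \circ \E)_*(x) = \psi(y) = \psi(\xi^n f(\xi) y) = \tau_*\big(D_* \xi^n f(\xi) y\big). \]
By naturality of $\xi$ and $D_*$, the element $D_* \xi^n f(\xi) y$ vanishes in $\mathsf{K}(C)$. So the right side is zero.
\end{proof}

\section{Embeddings Along a Chain}\label{sec:Embeddings}

In this section, $A \neq 0$ is a nuclear $C^*$-algebra with a balanced chain, and $A/I$ satisfies the UCT for every member $I$ of the chain. We will embed $A$ into an AF-algebra. Starting from the zero representation and moving down the chain, we repeatedly make a compact perturbation which contains a representation with a smaller kernel.

For $a \in A^+$, the function $I \mapsto \|a + I\|$ takes intersections in the chain to suprema and closures of unions to infima. Using a weighted sum of countably many of these functions, we may write the chain as an increasing family $(I_t)_{t \in T}$, where $T \subseteq [0,1]$ is compact, $I_0 = 0$, $I_1 = A$, and each $t \mapsto \|a + I_t\|$ is continuous. So the algebras $(A/I_t)^+$ form a unital continuous field of nuclear $C^*$-algebras. By \cite[Theorem 3.2]{Blanchard}, this field embeds unitally into the trivial field with fiber $\mathcal{O}_2$. Fixing a unital inclusion $\mathcal{O}_2 \subseteq \B(H)$, we obtain a point-norm continuous family
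\[ \rho_t: A \to \mathcal{O}_2 \subseteq \B(H), \qquad \ker \rho_t = I_t, \]
and Theorem \ref{thm:Absorbing}(1) applies to $\rho_t$ as a representation of $A/I_t$. Note that $\rho_1 = 0$. Intervals will be taken in $T$, and $F$ will always denote a finite self-adjoint set of contractions in $A$.

\begin{definition}
For $s < t$ in $T$, a \emph{link} $L = (E, \alpha, c)$ over $[s,t]$ consists of an AF-algebra $E$, an injective $*$-homomorphism $\alpha: \K \to \K \otimes E$, and a bounded self-adjoint linear map $c: A \to \K \otimes E$. We put $\lambda(a) = \rho_t(a) \otimes 1 + c(a) \in \B(H) \otimes E^+$ and
\[ |L|_F = \max_{a \in F} \|c(a)\|, \qquad \eta_F(L) = \max_{a \in F} \sup_{\|k\| \leq 1} \|\lambda(a)\alpha(k) - \alpha(\rho_s(a)k)\|. \]
The link is \emph{exact} if $\lambda$ is multiplicative and $\eta_F(L) = 0$ for all $F$.
\end{definition}

We write $E_L$, $\alpha_L$, $c_L$, $\lambda_L$ when necessary, and we often suppress tensor factors $\mathrm{id}$ and $1$. If $L' = (E', \alpha', c')$ is a link over $[r,s]$, the \emph{product} is the link over $[r,t]$ given by
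\[ LL' = (E \otimes E'^+,\ \alpha \circ \alpha',\ c \otimes 1 + \alpha \circ c'). \]
Longer products are bracketed from the left, so their algebra is $E_1 \otimes E_2^+ \otimes \cdots \otimes E_k^+$. Any other bracketing gives the same maps, with values in a subalgebra.

The \emph{amplification} of $L$ by a non-zero projection $p$ in an AF-algebra $B$ is $(E \otimes B, \alpha \otimes p, c \otimes p)$. Amplification preserves $|L|_F$, $\eta_F(L)$, exactness, and the bound $\|\lambda\| \leq 3$. Amplifying a product is the same as amplifying its first factor.

Represent each $E^+$ faithfully on a Hilbert space, extend $\alpha$ normally to $\B(H)$, and put $q = \alpha(1)$. For $a \in F$, both $\lambda(a)q$ and $q\lambda(a)$ are within $\eta_F(L)$ of $\alpha(\rho_s(a))$. Consequently
\begin{equation}\label{eq:Block}
\big\| \lambda_{LL'}(a) - \big( \alpha(\lambda_{L'}(a)) \oplus (1-q)\lambda(a)(1-q) \big) \big\| \leq 2\eta_F(L), \qquad a \in F.
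\end{equation}
This block form is the reason that the main errors in a product do not add up.

\begin{lemma}\label{lem:Product}
Let $L = L_1 \cdots L_k$ be a product of links, lying over $[s,t]$, with $\eta_F(L_i) \leq \eta$ for all $i$. Then $\eta_F(L) \leq k\eta$. If also $k\eta \leq 1$ and $\|\lambda_i\| \leq 3$ for all $i$, then $\|\rho_s(a)\| - k\eta \leq \|\lambda_L(a)\| \leq 5$ for $a \in F$, and whenever $a, b, ab \in F$,
\[ \|\lambda_L(ab) - \lambda_L(a)\lambda_L(b)\| \leq \max_i \|\lambda_i(ab) - \lambda_i(a)\lambda_i(b)\| + 20k\eta. \]
\end{lemma}

\begin{proof}
For two links $L$ and $L'$, the operator $\lambda_{LL'}(a)\alpha(q')$ is within $\eta_F(L)$ of $\alpha(\lambda_{L'}(a)q')$. So $\eta_F$ is subadditive. This gives the first claim and the lower bound.

By repeated use of \eqref{eq:Block}, $\lambda_L$ is within $2k\eta$ on $F$ of a direct sum $\Lambda$ of multiples of $\lambda_k$ and of the compressions $(1-q_i)\lambda_i(\cdot)(1-q_i)$. Hence $\|\lambda_L(a)\| \leq 5$. Compressing $\lambda_i$ increases its multiplicative error at $(a,b)$ by at most $\|(1-q_i)\lambda_i(a)q_i\lambda_i(b)(1-q_i)\| \leq \eta^2$. Passing from $\Lambda$ to $\lambda_L$ increases it by at most $2k\eta(1 + 3 + 5)$.
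\end{proof}

\begin{definition}
Let $L$ and $M$ be links over the same interval. We write $L \rightsquigarrow_\varepsilon M$ on $F$ if there are an embedding $\iota: E_L \to E_M$ and unitaries $w_n \in 1 + \K \otimes E_M$ such that $w_n \iota(\alpha_L(k)) w_n^* \to \alpha_M(k)$ for all $k \in \K$ and
\[ \limsup_n \|w_n \iota(\lambda_L(a)) w_n^* - \lambda_M(a)\| \leq \varepsilon, \qquad a \in F. \]
Here $\iota$ is extended unitally to $E_L^+$.
\end{definition}

This relation persists when $E_M$ is enlarged.

\begin{lemma}\label{lem:Compose}
Suppose $L_i \rightsquigarrow_\varepsilon M_i$ on $F$ and $\eta_F(L_i), \eta_F(M_i) \leq \eta$ for $i = 1, \ldots, k$. Then $L_1 \cdots L_k \rightsquigarrow_{\varepsilon + 4k^2\eta} M_1 \cdots M_k$ on $F$.
\end{lemma}

\begin{proof}
By induction and Lemma \ref{lem:Product}, it is enough to prove the following: if $L \rightsquigarrow_\varepsilon M$, $L' \rightsquigarrow_\varepsilon M'$, and $\eta_F(L), \eta_F(M) \leq \eta$, then $LL' \rightsquigarrow_{\varepsilon + 8\eta} MM'$. After applying the embeddings, we may assume $E_L = E_M$ and $E_{L'} = E_{M'}$.

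Let $w_n$ and $w'_m$ be the given unitaries. Let $L_n$ and $L'_m$ be the links obtained by conjugating $\alpha$ and $\lambda$ by them, so that $\eta_F(L_n) \leq \eta$. The unitary
\[ \big(1 + \alpha_{L_n}(w'_m - 1)\big)(w_n \otimes 1) \]
conjugates $\alpha_{LL'}$ to $\alpha_{L_nL'_m}$. By two applications of \eqref{eq:Block}, it conjugates $\lambda_{LL'}$ to within $4\eta$ of $\lambda_{L_nL'_m}$ on $F$. As $n \to \infty$ and then $m \to \infty$, the maps $\alpha_{L_nL'_m}$ converge pointwise to $\alpha_{MM'}$.

Fix $a \in F$ and put $z_n = \lambda_{L_n}(a) - \lambda_M(a)$ and $y_m = c_{L'_m}(a) - c_{M'}(a)$. For fixed $m$,
\[ \lambda_{L_nL'_m}(a) - \lambda_{MM'}(a) = z_n + \alpha_M(y_m) + o(1) \qquad (n \to \infty). \]
Let $e \in \K$ be a projection. In the limit, both $\lambda_{L_n}(a)\alpha_M(e)$ and $\lambda_M(a)\alpha_M(e)$ are within $\eta$ of $\alpha_M(\rho_s(a)e)$. So $\limsup_n \|z_n\alpha_M(e)\| \leq 2\eta$, and the same holds for $z_n^*$. Cutting by $\alpha_M(e)$ and its complement gives
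\[ \limsup_n \|z_n + \alpha_M(y_m)\| \leq \max(\varepsilon, \|y_m\|) + 4\eta + \|y_m - ey_me\|. \]
The last term can be made arbitrarily small, and $\limsup_m \|y_m\| \leq \varepsilon$. A diagonal sequence of the unitaries above completes the proof.
\end{proof}

Next we show that any two small links are close to each other.

\begin{lemma}\label{lem:Rotate}
Let $L$ and $M$ be links over $[s,t]$ such that $|L|_F$, $|M|_F$, $\eta_F(L)$, and $\eta_F(M)$ are at most $\varepsilon$. Then $L \rightsquigarrow_{15\varepsilon} M'$ on $F$ for some amplification $M'$ of $M$.
\end{lemma}

\begin{proof}
Let $e_{ij}$ and $f_{ij}$ be matrix units for $\K$ and $M_2$. Let $M'$ be the amplification of $M$ by $\alpha_L(e_{11}) \otimes f_{11} \in \K \otimes E_L \otimes M_2$. After reordering the factors, $E_{M'} = (\K \otimes E_M) \otimes E_L \otimes M_2$, and we define $\iota(x) = \alpha_M(e_{11}) \otimes x \otimes f_{22}$. The maps $\alpha = \iota \circ \alpha_L$ and $\beta = \alpha_{M'}$ have orthogonal ranges. Exchanging the two copies of $\K$ and applying $f_{12}$ shows that there is $v \in \K \otimes E_{M'}$ with $v^*v = \alpha(e_{11})$ and $vv^* = \beta(e_{11})$. The strong sum $W = \sum_i \beta(e_{i1}) v \alpha(e_{1i})$ is a partial isometry from $\alpha(1)$ to $\beta(1)$ with $W\alpha(x) = \beta(x)W$ for $x \in \B(H)$.

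Choose an approximate unit $(g_n)$ of $\K$ which is quasicentral for $\rho_s(A)$ and satisfies $g_n e_{ii} = e_{ii}$ for $i \leq n$. Put
\[ w_n = \exp\Big( \frac{\pi}{2} \big( W\alpha(g_n) - \alpha(g_n)W^* \big) \Big) \in 1 + \K \otimes E_{M'}. \]
Then $w_n\alpha(e_{ij})w_n^* = \beta(e_{ij})$ for $i, j \leq n$.

Let $a \in F$ and $r = \rho_t(a) \otimes 1$. Both $r\alpha(1)$ and $\alpha(1)r$ are within $2\varepsilon$ of $\alpha(\rho_s(a))$, and similarly for $\beta$. Hence $\|[r, W\alpha(g_n)]\| \leq 4\varepsilon + \|[\rho_s(a), g_n]\|$. The same holds for $a^*$, so $\limsup_n \|[r, w_n]\| \leq 4\pi\varepsilon$. Both $\iota(\lambda_L(a))$ and $\lambda_{M'}(a)$ are within $\varepsilon$ of $r$, and $4\pi + 2 < 15$.
\end{proof}

The next two lemmas produce links. Write $\osc(a; s, t)$ for the diameter of $\{\rho_u(a) : s \leq u \leq t\}$.

\begin{lemma}\label{lem:Approximate}
Let $t = t_0 > t_1 > \cdots > t_m = s$ in $T$, and fix $F$ and $\eta > 0$. There are links $P_i$ over $[t_i, t_{i-1}]$ with $\|\lambda_i\| \leq 3$ and $\eta_F(P_i) \leq \eta$ such that, for $a \in F$,
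\[ \|c_i(a)\| \leq \osc(a; t_i, t_{i-1}) \qquad \text{and} \qquad \|c_{P_1 \cdots P_m}(a)\| \leq 2\osc(a; s, t) + \eta. \]
\end{lemma}

\begin{proof}
By nuclearity and Glimm's lemma \cite[Section 1.7]{BrownOzawa}, the inclusion $\mathcal{O}_2 \subseteq \B(H)$ is a point-norm limit of maps $b \mapsto \psi(pbp)$, where $p \in \K$ is a projection and $\psi: \B(pH) \to \B(H)$ is unital and completely positive. Let $\delta = \eta/(8m)$. Applying Stinespring's theorem to such a $\psi$, we find $p$ and an isometry $V: H \to pH \otimes H$ with
\[ \|(b \otimes 1)V - Vb\| \leq \delta \qquad \text{for all } b = \rho_{t_i}(a),\ a \in F. \]
Define $P_i$ by
\[ E_i = \K + \CC 1, \qquad \alpha_i(k) = VkV^*, \qquad c_i(a) = p\big(\rho_{t_i}(a) - \rho_{t_{i-1}}(a)\big)p \otimes 1_{E_i}. \]
Then $\|\lambda_i(a)V - V\rho_{t_i}(a)\| \leq 3\delta$ for $a \in F$, and all claims but the last follow.

Fix $a \in F$ and put $x_i = \lambda_i(a) - \rho_t(a)$ and $X_i = \lambda_{P_i \cdots P_m}(a) - \rho_t(a)$. Then $\|x_i\| \leq 2\osc(a;s,t)$, and $x_iV$ is within $4\delta$ of $V(\rho_{t_i}(a) - \rho_t(a))$. As in \eqref{eq:Block}, $X_i$ is within $8\delta$ of the direct sum of $\alpha_i(X_{i+1})$ and a compression of $x_i$. Since $X_m = x_m$, induction gives $\|X_1\| \leq 2\osc(a;s,t) + 8m\delta$. Finally, $X_1 = c_{P_1 \cdots P_m}(a)$.
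\end{proof}

\begin{lemma}\label{lem:Exact}
There is an exact link over every jump. Given $F$ and $\varepsilon > 0$, all but finitely many jumps have an exact link $L$ with $|L|_F \leq \varepsilon$.
\end{lemma}

\begin{proof}
Consider a jump $I = I_s \subsetneq J = I_t$. By a \emph{lift} we mean a $*$-homomorphism $\theta: A \to M(\K(H^r) \otimes D)$ with kernel $I$ which agrees with $\rho_t^{\oplus r} \otimes 1$ modulo $\K(H^r) \otimes D$, where $r \geq 1$ and $D$ is a simple unital AF-algebra.

\emph{Step 1: a lift which differs from $\rho_t^{\oplus r}$ by less than $\varepsilon$ on $F$ gives an exact link with $|L|_F < \varepsilon$.} By Theorem \ref{thm:Absorbing}(1) we may assume $r = 1$. The unital extension of $\theta$ to $(A/I)^+$ is injective. Since $D$ is simple, the ideal generated by any non-zero element of $M(\K \otimes D)$ contains $e_{11} \otimes 1_D$, and $e_{11} \otimes 1_D \otimes 1_H$ is equivalent to the unit of $M(\K \otimes D \otimes \K)$. So $\theta \otimes 1_H$ is an absorbing representation of $A/I$, by Theorem \ref{thm:Absorbing}(2). So is $\rho_s \otimes 1_D$. Hence there is a unitary $U: H \otimes D \to H \otimes D \otimes H$ such that $U(\rho_s(a) \otimes 1)U^* - \theta(a) \otimes 1$ lies in $\K \otimes D \otimes \K$ for all $a$ and is as small as we wish on $F$. The required link is
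\[ E = D \otimes (\K + \CC 1), \quad \alpha(k) = U(k \otimes 1)U^*, \quad c(a) = U(\rho_s(a) \otimes 1)U^* - \rho_t(a) \otimes 1_E. \]

\emph{Step 2: lifts exist, with a choice of $KK$-class.} The trace belonging to the jump descends to a faithful trace $\tau$ on $J/I$, and $\tau_*$ annihilates the index map $K_1(A/J) \to K_0(J/I)$. The algebra $J/I$ satisfies the UCT because $A/I$ and $A/J$ do. Let $h \in J/I$ be strictly positive, and let $q_n$ be non-zero orthogonal projections in the universal UHF-algebra $\mathcal{Q}$. The element $\sum_n 2^{-n}(h - 1/n)_+ \otimes q_n$ generates a full hereditary subalgebra $B$ of $(J/I) \otimes \mathcal{Q}$. If the $q_n$ are small enough, the product trace is bounded on $B$, and we rescale $\tau$ to make it a state.

Apply Theorem \ref{thm:Schafhauser} to $B$. Compose with a unital map into the simple AF-algebra $D$ whose ordered $K_0$-group is the rational span in $\R$ of the traces of the projections in the target. Since $B$ is stably isomorphic to $(J/I) \otimes \mathcal{Q}$, we obtain an embedding $\sigma: J/I \to \K \otimes D$ with $K_0(\sigma) = \tau_*$.

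Now $A/I$ acts on the closed submodule $\sigma(J/I)(H \otimes D)$. By Kasparov's stabilization theorem we get $\bar\sigma: A/I \to M(\K \otimes D)$, which embeds $J/I$ into $\K \otimes D$ and induces $\tau_*$ on $K_0(J/I)$. The resulting extension of $A/J$ has zero index map, and so has trivial class by \eqref{eq:UCT}. By Theorem \ref{thm:KK}(1), a unitary conjugate $\theta_0$ of $\bar\sigma \oplus \rho_t$ is a lift. With Step 1, this proves the first assertion.

Let $\kappa: K_0(A/I) \to K_0(D)$ be any homomorphism which pulls back to $\tau_*$ on $K_0(J/I)$. Then $\kappa - [\theta_0, \rho_t]$ vanishes on the image of $K_0(J/I)$. Since $K_0(D)$ is divisible, it factors through $K_0(A/J)$. By \eqref{eq:UCT} and Theorem \ref{thm:KK}(2), it equals $[\theta_1, \rho_t]$ for some $\theta_1$ vanishing on $J$. So $\theta = \theta_0 \oplus \theta_1$ is a lift with $[\theta, \rho_t^{\oplus 2}] = \kappa$.

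\emph{Step 3: most lifts can be made small.} The argument is modelled on Dadarlat's description of convergence in Kasparov groups \cite{Dadarlat}. Suppose the second assertion fails for infinitely many jumps $[s_j, t_j]$. Passing to a subsequence, we may assume that they converge to a point and that $u = \inf_j s_j$ satisfies $\|\rho_u(a) - \rho_{t_j}(a)\| < \varepsilon/4$ for all $j$ and all $a \in F$. Let $D_j$ be the AF-algebra from Step 2.

Exhaust $K_0(A/I_u) \otimes \Q$ by finite-dimensional subspaces $0 = R_0 \subseteq R_1 \subseteq \cdots$. The dimension of the image of $R_m$ in $K_0(A/I_v) \otimes \Q$ decreases with $v \geq u$, so it drops across only finitely many jumps. Hence there are integers $m(j) \to \infty$ such that the images of $R_{m(j)}$ and $K_0(I_{t_j}/I_{s_j}) \otimes \Q$ in $K_0(A/I_{s_j}) \otimes \Q$ meet trivially. By Step 2, there are lifts $\theta_j$ whose classes $\kappa_j$ vanish on the image of $R_{m(j)}$.

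The $\kappa_j$ together define a homomorphism $K_0(A/I_u) \to K_0(\bigoplus_j D_j)$. Write it as $[\psi, \rho_u]$, using \eqref{eq:UCT} and Theorem \ref{thm:KK}(2). The components $\psi_j$ of $\psi$ satisfy $\|\psi_j(a) - \rho_u(a)\| \to 0$ for every $a$, and
\[ [\theta_j \oplus \rho_u,\ \rho_{t_j}^{\oplus 2} \oplus \psi_j] = 0 \quad \text{in } KK(A/I_u, D_j). \]
By Theorem \ref{thm:KK}(3), there is a unitary $w$, scalar modulo the compact operators, which conjugates $\theta_j \oplus \rho_u \oplus \rho_u$ to within $\varepsilon/4$ of $\rho_{t_j}^{\oplus 2} \oplus \psi_j \oplus \rho_u$ on $F$. Then $w(\theta_j \oplus \rho_{t_j}^{\oplus 2})w^*$ is a lift, and for large $j$ it differs from $\rho_{t_j}^{\oplus 4}$ by less than $\varepsilon$ on $F$. By Step 1, this is a contradiction.
\end{proof}

\begin{theorem}\label{thm:Embedding}
Let $A$ be a nuclear $C^*$-algebra with a balanced chain. If $A/I$ satisfies the UCT for every member $I$ of the chain, then $A$ is AF-embeddable.
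\end{theorem}

\begin{proof}
Let $A_0$ be a countable dense $*$-subalgebra of $A$ over $\Q(i)$. Let $F_1 \subseteq F_2 \subseteq \cdots$ exhaust its unit ball, and put $\varepsilon_n = 2^{-n}$. Call $[s,t]$ \emph{$n$-short} if $\osc(a;s,t) \leq \varepsilon_n$ for $a \in F_n$ and every jump in $[s,t]$ has an exact link with $|L|_{F_n} \leq \varepsilon_n$. By uniform continuity and Lemma \ref{lem:Exact}, every interval can be divided into finitely many intervals, each of which is $n$-short or a jump.

An \emph{$n$-stage} is a product $L_1 \cdots L_k$ over $[0,1]$ such that, for every $i$,
\begin{enumerate}
\item $\|\lambda_i\| \leq 3$ and $\eta_{F_n}(L_i) \leq \varepsilon_n/k^2$, and
\item either $L_i$ is exact, or its interval is $n$-short and $|L_i|_{F_n} \leq \varepsilon_n$.
\end{enumerate}
A $1$-stage exists by Lemmas \ref{lem:Approximate} and \ref{lem:Exact}. Given an $n$-stage $L = L_1 \cdots L_k$, we construct an $(n+1)$-stage in two moves. The exact factors are left alone. Divide the intervals of the other factors into $(n+1)$-short intervals and jumps, and let $l \geq k$ be the total number of intervals which results.

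For each inexact $L_i$, apply Lemma \ref{lem:Approximate} to its subdivision, with $F_{n+1}$ and $\eta = \varepsilon_{n+1}/l^3$. The resulting product $M_i$ has $|M_i|_{F_n} \leq 3\varepsilon_n$ and $\eta_{F_n}(M_i) \leq l\eta \leq \varepsilon_n/k^2$. By Lemma \ref{lem:Rotate}, after amplifying the first factor of $M_i$, we have $L_i \rightsquigarrow_{45\varepsilon_n} M_i$ on $F_n$. Substituting the $M_i$ gives a product $M$ of $l$ links, and $L \rightsquigarrow_{49\varepsilon_n} M$ on $F_n$ by Lemma \ref{lem:Compose}.

Now let $P$ be a new factor of $M$ which lies over a jump. This jump is contained in an $n$-short interval. So $|P|_{F_n} \leq \varepsilon_n$, and Lemma \ref{lem:Rotate} gives an exact link $P'$ with $P \rightsquigarrow_{15\varepsilon_n} P'$ on $F_n$. Replacing every such $P$ by $P'$ produces an $(n+1)$-stage $L'$, and $M \rightsquigarrow_{19\varepsilon_n} L'$ on $F_n$ by Lemma \ref{lem:Compose}.

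Let $E^{(n)}$ and $\lambda^{(n)}$ belong to the $n$th stage. Since $\rho_1 = 0$, the map $\lambda^{(n)}$ takes values in the AF-algebra $\K \otimes E^{(n)}$. The two moves give embeddings $\Theta_n: \K \otimes E^{(n)} \to \K \otimes E^{(n+1)}$ with
\[ \|\Theta_n(\lambda^{(n)}(a)) - \lambda^{(n+1)}(a)\| \leq 70\varepsilon_n, \qquad a \in F_n. \]
The inductive limit is an AF-algebra, and in it $\lambda^{(n)}(a)$ converges to an element $\varphi(a)$ for each $a \in A_0$. If $a, b, ab \in F_n$, then by (2) each factor of the $n$th stage has multiplicative error at most $4\varepsilon_n$ at $(a,b)$. Lemma \ref{lem:Product} now shows that $\varphi$ is bounded and multiplicative and that $\|\varphi(a)\| \geq \|\rho_0(a)\| = \|a\|$. It is also $\Q(i)$-linear and self-adjoint, so it extends to an embedding of $A$.
\end{proof}

\section{Finiteness}\label{sec:Finiteness}

\begin{theorem}\label{thm:Main}
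Let $G$ be an amenable \'etale groupoid and let $C$ be a $G$-algebra. Suppose that $C$ is type I or, more generally, that $C$ is nuclear and $(C/J) \rtimes G$ satisfies the UCT for every invariant ideal $J$. The following conditions are then equivalent:
\begin{enumerate}
\item $C \rtimes G$ is AF-embeddable;
\item $C \rtimes G$ is quasidiagonal;
\item $C \rtimes G$ is stably finite;
\item $C \rtimes G$ has a chain of ideals of the form $J \rtimes G$ which is balanced by regular traces.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:UCT}, the first hypothesis on $C$ implies the second. Every $C^*$-algebra satisfies $(1) \Rightarrow (2) \Rightarrow (3)$, and $(4) \Rightarrow (1)$ is Theorem \ref{thm:Embedding}.

Assume (3) and put $A = C \rtimes G$. Theorem \ref{thm:Chain} gives a balanced chain $\mathcal{T}$ in $A^+$. For $I \in \mathcal{T}$, the ideal $I \cap C$ of $C$ is invariant. The map $I \mapsto I \cap C$ preserves intersections and closures of increasing unions, and so does $J \mapsto J \rtimes G$, by \eqref{eq:Ideal} and continuity. So the ideals $(I \cap C) \rtimes G$ form a chain in $A$.

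Let $J \rtimes G \subsetneq J' \rtimes G$ be a jump in this chain. Take the largest $I \in \mathcal{T}$ with $I \cap C = J$ and the smallest $I' \in \mathcal{T}$ with $I' \cap C = J'$. Then $I \subsetneq I'$ is a jump in $\mathcal{T}$. Let $\tau$ be the restriction of its trace to $J' \rtimes G \subseteq I'$. Then $\tau_*$ vanishes on the kernel of $K_0(J' \rtimes G) \to K_0(A)$. By Theorem \ref{thm:Regular}, so does $(\tau \circ \E)_*$. The null ideal of the regular trace $\tau \circ \E$ is
\[ \{ x \in J' \rtimes G : \E(x^*x) \in I \cap C \}, \]
which is $J \rtimes G$ by \eqref{eq:Ideal}. This proves (4).
\end{proof}

For $C = C_0(X)$, condition (4) asks for a chain of invariant open subsets of $X$ in which each jump $U \subsetneq U'$ carries an invariant Radon measure on $U' \setminus U$ which has full support and whose trace annihilates the index map.

\begin{corollary}\label{cor:Cartan}
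Let $A$ be the $C^*$-algebra of a twist over an amenable \'etale groupoid; for instance, let $A$ be any nuclear $C^*$-algebra with a Cartan subalgebra. If $A$ is stably finite, then $A$ is AF-embeddable, and in particular quasidiagonal.
\end{corollary}

\begin{proof}
An algebra with a Cartan subalgebra is the reduced algebra of a twist over an \'etale groupoid \cite{Renault}, and the groupoid is amenable if the algebra is nuclear \cite{Takeishi}. By \cite{vanErpWilliams}, the algebra of a twist over $G$ is stably isomorphic to $C \rtimes G$, where $C$ is the type I algebra of compact operators on a continuous field of Hilbert spaces over $X$ (see also \cite[Section 3]{BarlakLi}). Stable finiteness and AF-embeddability are invariant under stable isomorphism, so Theorem \ref{thm:Main} applies.
\end{proof}

\begin{corollary}\label{cor:Examples}
Stable finiteness, quasidiagonality, and AF-embeddability are equivalent for each of the following:
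\begin{enumerate}
\item crossed products $C_0(X) \rtimes \Gamma$ by amenable actions of countable groups, including all actions of $\Z^2$;
\item type I $C^*$-algebras and their crossed products by countable amenable groups;
\item the $C^*$-algebras of arbitrary topological graphs.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:Main} to the transformation groupoid in (1), to the group in (2), and to the boundary path groupoid of \cite{Yeend} in (3).
\end{proof}

\begin{remark}
The criteria in \cite{Pimsner} and \cite{SchafhauserTG} involve only approximate orbits, while condition (4) involves $K$-theory. In the setting of Corollary \ref{cor:Cartan}, no criterion in terms of orbits alone is possible, because stable finiteness depends on the twist.

Let $X$ consist of $[0,1]$ and isolated points $x_n$, $n \in \Z$, where $x_n \to 1$ as $n \to -\infty$ and $x_n \to 0$ as $n \to \infty$. Let $f$ fix $[0,1]$ pointwise and send $x_n$ to $x_{n+1}$. Let $\Z^3$ act so that the first two generators act trivially and the third acts by $f$. Every point is pseudoperiodic for $f$, so $C(X) \rtimes \Z^3 \cong C(\mathbb{T}^2) \otimes (C(X) \rtimes_f \Z)$ is AF-embeddable by \cite{Pimsner}.

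Let $\theta: X \to [0,1]$ be the retraction with $\theta(x_n) = 1$ for $n < 0$ and $\theta(x_n) = 0$ for $n \geq 0$. The function $e^{2\pi i\theta}$ is invariant, so we may twist the commutation relation of the first two generators by it. The twisted algebra is $B \rtimes_f \Z$, where $B$ is the pullback under $\theta$ of the field of rotation algebras over $[0,1]$. That field has a $K_0$-class whose trace in the fiber at $t$ is $t$ \cite{Elliott}. Let $y \in K_0(B)$ be its pullback. Since $\theta$ and $\theta \circ f^{-1}$ differ only at $x_0$, the class $f_*y - y$ lies in the direct summand $C(\mathbb{T}^2)$ of $B$ at $x_0$, where it has rank one. It is therefore the class of a non-zero projection. This class vanishes in $K_0(B \rtimes_f \Z)$, so the twisted algebra is not stably finite.
\end{remark}

\end{document}
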